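\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\mT}{\mathcal T}
\newcommand{\mV}{\mathcal V}
\newcommand{\mC}{\mathcal C}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mN}{\mathcal N}
\newcommand{\mO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\sH}{\mathsf H}
\newcommand{\sB}{\mathsf B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Pic}{\operatorname{Pic}}
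\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}

\title[Manin's conjecture for quartic del Pezzo surfaces]
{Manin's conjecture for quartic del Pezzo surfaces of Picard rank at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a smooth quartic del Pezzo surface over a number field, with a rational point and with Picard rank at least two. We prove the Manin--Peyre conjecture for $S$, together with equidistribution. The proof evaluates the summation functional of a universal torsor in several models.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Surfaces}
Let $F$ be a number field with ring of adeles $\A$. Let $S$ be a quartic del Pezzo surface over $F$, that is, a smooth intersection of two quadrics in $\PP^4$. We assume that $S(F)\ne\emptyset$. Denote by $\omega$ the anticanonical class, by $\rho$ the rank of $\Pic S$, and by $U$ the complement of the sixteen lines. An adelic metric on $\omega$ defines a height $\sH$ on $S(F)$ and Peyre's Tamagawa measure $\tau$ on $S(\A)$.

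Let $\fa=\operatorname{Hom}(\Pic S,\R)$, regarded as the space of Galois invariant functionals on $\Pic\bar S$. Its measure gives $\operatorname{Hom}(\Pic S,\Z)$ covolume one. Let $\fa^+$ be the cone of functionals that are non-negative on the lines, and put
$$\alpha=\frac1{(\rho-1)!}\int_{\fa^+}\exp(-\lambda(\omega))\,d\lambda,\qquad \beta=|H^1(F,\Pic\bar S)|.$$

\begin{Thm}\label{manin}
Suppose that $\rho\ge2$. For every continuous function $f$ on $S(\A)$,
$$\sum_{x\in U(F),\ \sH(x)\le\sB}f(x)=\Big(\alpha\beta\int_{S(\A)^{\rm Br}}f\,d\tau+o(1)\Big)\sB(\log\sB)^{\rho-1},\qquad \sB\to\infty.$$
\end{Thm}

For $f=1$ this is the conjecture of Manin and Peyre \cite{FMT,P95}. The theorem applies to every $S$ with a line or a conic defined over $F$, for example to the blow-up of the plane in a point of degree five. It includes the minimal conic bundles, which are not $F$-rational and can have $\beta>1$. We obtain no explicit error term, and we do not treat $\rho=1$.

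\subsection{Known results}
In degree at least six the conjecture follows from the toric case \cite{BT}. In degree five it was proved for split surfaces in \cite{Br,BD}, and for the general conic bundle over $\Q$ in \cite{HBL}.

In degree four, de la Bret\`eche and Browning \cite{BB} proved it for one surface over $\Q$. The recent account in \cite{Ta} lists this as the only known smooth case of degree at most four over a number field. Browning and Sofos \cite{BS} obtained the right order of magnitude for quartic conic bundles over $\Q$. For split quartic surfaces over $\mathbb F_q(t)$ see \cite{DLTT}.

\subsection{Sums over cones}
Our starting point is the work of Gurevich and Kazhdan \cite{GK} on the functional $\theta_X(\phi)=\sum_{x\in X(F)}\phi(x)$, where the cone $X$ carries a minimal representation. They regard this sum as a piece of an automorphic form. When the model at hand is not suitable for the computation, they transfer the functional to another model.

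For their pair $(D_5,A_4)$, the variety $X$ is the cone over the Grassmannian $Gr(2,5)$. An open part of this cone is the universal torsor of a quintic del Pezzo surface \cite{Sk}. This suggests studying the sum over a universal torsor of $S$. Our passage between models resembles that of \cite{GK}. Its theorems concern function fields and are not used here.

\subsection{Main Theorem: the functional $\theta$}
Let $\pi:\mT\to S$ be a universal torsor under the torus $T$ with character group $\Pic\bar S$. It has a gauge form, unique up to $F^\times$, on which $T$ acts by $\omega$. This gives a measure on $\mT(\A)$. No convergence factors are needed, since the local volumes are $1+O(q^{-2})$, where $q$ is the order of the residue field. Put
$$\theta(\phi)=\sum_{x\in\mT(F),\ \pi(x)\in U}\phi(x),\qquad (t\phi)(x)=\phi(t^{-1}x).$$

For $\lambda\in\fa$ write $\la D\ra=\exp\lambda(D)$ and $B=\la\omega\ra$. Let $t_\lambda\in T(F_\infty)$ be the element on which each character $D$ takes the value $\la D\ra^{1/[F:\Q]}$. We call $\lambda$ {\sl $\delta$-regular} if
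\begin{itemize}
\item $\lambda(\ell)\ge\delta\log B$ for every line $\ell$, and
\item $|\lambda(\omega-2C)|\ge\delta\log B$ for every conic class $C$ such that $\omega-2C$ is not identically zero on $\fa$.
\end{itemize}

\begin{Thm}\label{main}
Let $\rho\ge2$, and let $\phi$ be a test function on $\mT(\A)$ in the sense of Section \ref{prel}.
\begin{enumerate}
\item One has $\theta(t_\lambda\phi)\ll B$ for all $\lambda\in\fa$.
\item For fixed $\delta>0$ one has $\theta(t_\lambda\phi)=B(\int\phi+o(1))$ as $B\to\infty$, uniformly in $\delta$-regular $\lambda$.
\end{enumerate}
\end{Thm}

The walls $\lambda(\omega-2C)=0$ cut $\fa$ into chambers. In each chamber we use a model in which $\theta$ is an average of point counts in lattices of rank two and small covolume. One of these models is built from the functional $\theta_X$ of $(D_5,A_4)$. For minimal surfaces the lattices are indexed by the points of a cone $\mV$, given by two quadrics in eight variables. We write the critical part of the sum over $\mV$ as a unipotent period of an automorphic function.

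The use of torsors is due to Salberger and Peyre \cite{Sal,P98}, and Theorem \ref{main} is in the spirit of Peyre's counting with all heights \cite{P21}. The chambers extend the hyperbola method of \cite{BB,HBL}. Other borrowed ideas are credited where they occur.

\subsection{Outline of the paper}
Section \ref{prel} contains three lemmas on lattices. The models are constructed in Section \ref{models}. Section \ref{lin} treats non-minimal surfaces. In Section \ref{cone} we count points on $\mV$, and Section \ref{conic} treats minimal surfaces. Theorem \ref{manin} is deduced in Section \ref{final}.

\section{Preliminaries}\label{prel}

\subsection{The field $F$}
We write $\fp$ for a prime of $F$ and $q=\Nm\fp$. For an \'etale $F$-algebra $K=\prod K_j$ put $m_j=[K_j:F]$. Let $|\cdot|_j$ be the idelic norm of $K_j$, and $|\cdot|_K=\prod|\cdot|_j$. Positive reals are embedded diagonally at the archimedean places. We regard $K$ and $K^\times$ also as $F$-varieties. Adelic measures are Tamagawa measures, and $[G]=G(F)\backslash G(\A)$. In exponents, $c$ denotes a small positive constant that may vary.

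The set $\Sigma$ consists of all places above a finite set of places of $\Q$ containing $\infty$. It is so large that all fixed data have good reduction and are unramified outside $\Sigma$, and that the ring $\mO_\Sigma$ of $\Sigma$-integers is principal. Ideals are always ideals in rings of $\Sigma$-integers. A {\sl test function} on $Y(\A)$ is the product of a non-negative $\phi_\Sigma\in C_c(Y(F_\Sigma))$ and the characteristic functions of $Y(\mO_\fp)$, $\fp\notin\Sigma$, for some such $\Sigma$.

For compact $\Omega\subset\A_K$ one has
\begin{equation}\label{box}
\#(K^\times\cap a\Omega)\ll|a|_K,\qquad a\in\A_K^\times.
\end{equation}
Indeed, modulo $K^\times$ and a compact set each $a_j$ is a positive real, and the set is empty unless all $a_j\gg1$.

\subsection{Lattices of rank two}
Let $M=K^2$. Let $M^*\subset M$ be the Weil restriction of the plane without its origin. For $g\in GL_2(\A_K)$ and $w\in M^*(F)$ put
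$$\mu_j(g,w)=|\det g|_j\,\|g^{-1}w\|_j^2,\qquad\mu_j(g)=\min_w\mu_j(g,w).$$
Here $\|\cdot\|_j$ is the product of the normalized local norms, Euclidean or Hermitian at infinity. We omit the index for the product over $j$. Reduction theory gives
\begin{equation}\label{siegel}
g=\gamma\diag(a,b)k,\qquad a_j\gg b_j>0,\qquad\mu_j(g)\asymp|b/a|_j\ll1,
\end{equation}
with $\gamma\in GL_2(K)$ and $k$ in a fixed compact set. We call $g$ {\sl $B^\delta$-dense} if $|\det g|_j\mu_j(g)\ge B^\delta$ for all $j$. Then $|b|_j^2\gg B^\delta$.

\begin{Lem}\label{prim}
For compact $\Omega\subset M^*(\A)$ one has $\#(M^*(F)\cap g\Omega)\ll\prod_j(1+|\det g|_j)$.
\end{Lem}
\begin{proof}
We may assume that $K$ is a field and $g=\diag(a,b)$. For a point $(x,0)$ the idele $x/a$ lies in a compact subset of $\A_K^\times$, so there are $O(1)$ such points. Other points exist only if $b\gg1$, and then there are $O(|ab|_K)$ of them.
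\end{proof}

Put $u(\alpha)(x,y)=(x,y+\alpha x)$. The next lemma is the non-divergence argument of Margulis and Dani in rank one.

\begin{Lem}\label{nondiv}
Let $\alpha\in K_\infty^\times$. Let $\nu$ be a probability measure on $GL_2(K)\backslash GL_2(\A_K)$ that is right invariant under $u(\R\alpha)$. Suppose that for almost every $g$, none of the functions $P_w(r)=\mu_j(gu(r\alpha),w)$ is a constant less than $1$. Then $\nu\{\mu_j<\epsilon\}\ll\epsilon^c$, with constants depending only on $K$.
\end{Lem}
\begin{proof}
The $P_w$ are polynomials of bounded degree. By the product formula, $P_wP_{w'}\ge1$ for distinct $w,w'\in\PP^1(K_j)$. So the sets $\{P_w<1\}$ are disjoint, and by hypothesis each is bounded.

Let $R$ be so large, in terms of $g$, that none of these sets contains $[-R,R]$. On each component of $\{P_w<1\}\cap[-R,R]$ the supremum of $P_w$ is then $1$. Hence $P_w<\epsilon$ on a proportion $O(\epsilon^c)$ of that component, and $\mu_j<\epsilon$ on a proportion $O(\epsilon^c)$ of $[-R,R]$. Integrate over $g$ and let $R\to\infty$.
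\end{proof}

\subsection{The sieve}
Fix $A,\delta>0$ and a closed subvariety $M_0\subset M$ of codimension at least two. Let $\Phi=\Phi_\Sigma\otimes\bigotimes_{\fp\notin\Sigma}1_{\Omega_\fp}$. Here $\Phi_\Sigma$ runs over a bounded equicontinuous family with common compact support, and $\Omega_\fp\subset M(\mO_\fp)$ is defined modulo $\fp$.

\begin{Lem}\label{sieve}
Let $g$ be $B^\delta$-dense and let $N_0\le B^A$ be a positive integer. Assume the following.
\begin{enumerate}
\item The entries of $g_\infty$ are $O(B^A)$. The matrix $g_\fp$ lies in a fixed compact set for $\fp\in\Sigma$, and has integral entries for $\fp\notin\Sigma$.
\item For $\fp\nmid N_0$ outside $\Sigma$, the matrix $g_\fp$ is invertible modulo $\fp$ and $\Omega_\fp=\{w:g_\fp w\bmod\fp\notin M_0\}$.
\item For $\fp\mid N_0$ outside $\Sigma$, the complement of $\Omega_\fp$ reduces into a hypersurface of degree at most $A$.
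\end{enumerate}
Then $\sum_{w\in M(F)}\Phi(g^{-1}w)=|\det g|_K(\int\Phi+o(1))$, uniformly as $B\to\infty$.
\end{Lem}
\begin{proof}
For finite $\fp\in\Sigma$ fix a lattice $\Lambda_\fp$ containing the supports, and put $\Lambda_\fp=M(\mO_\fp)$ otherwise. The sum runs over the $\Z$-lattice $\Lambda=M(F)\cap\prod g_\fp\Lambda_\fp$. By (\ref{siegel}), the successive minima of $g_\infty^{-1}\Lambda$ are $O(B^{-c})$. So in a reduced basis the sum is supported in a box with sides $\gg B^c$ and volume $V\asymp|\det g|_K$.

Let $P$ be a small multiple of $\log B$, so that the least common multiple of the integers up to $P$ is at most $B^{c/2}$. Replace $\Omega_\fp$ by $M(\mO_\fp)$ above all rational primes $p>P$. For the new function the assertion follows from Riemann sums in the residue classes modulo this least common multiple. Since $N_0$ has $O(\log B/\log P)$ prime factors $p>P$, the integral has changed by $o(1)$. It remains to count the points rejected at some $p>P$.

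For $p\mid N_0$, the rejected points are zeros of a non-zero polynomial modulo $p$ of bounded degree. There are $O(V/p+VB^{-c})$ of them, which is $o(V)$ in total.

For $p\nmid N_0$, take two coprime polynomials vanishing on $M_0$. Write their norms to $\Q$ in our basis and divide by the contents. This gives coprime integer polynomials of bounded degree and of height $B^{O(1)}$. Both are divisible by $p$ at a rejected point. We apply Ekedahl's sieve in the form \cite[Lemma 2.1]{BHB}. It states that for coprime polynomials of bounded degree and height at most $H$, in a box of volume $V$ and shortest side $B_{\min}$, the values have a common prime factor $p>P$ at
$$\ll V\log(VH)\big((P\log P)^{-1}+B_{\min}^{-1}\big)$$
points. In our case this is $o(V)$.
\end{proof}

\section{Models}\label{models}

\subsection{Admissible frames}
The ten conic classes of $\bar S$ form five pairs $\{C,\omega-C\}$. Classes from different pairs have intersection number $1$. The Weyl group $W(D_5)$ permutes the pairs and interchanges the members in an even number of them.

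A {\sl frame} is a non-empty Galois stable set $\mC$ of conic classes with at most one class from each pair. Put $m=|\mC|$. The classes $\omega-2C$, $C\in\mC$, are orthogonal and have square $-4$. So their orbit sums are non-zero, and none of them vanishes identically on $\fa$.

\begin{Def}
A frame is {\bf admissible} in each of the following cases:
\begin{itemize}
\item $m=5$;
\item $S$ has no line over $F$, and either $m=2$, or $m=3$ and $\mC$ is a single orbit;
\item $S$ is minimal and $m=1$.
\end{itemize}
\end{Def}

\begin{Lem}[Transition]\label{transition}
Let $\rho\ge2$. For every $\lambda\in\fa$ there is an admissible frame with $\lambda(\omega-2C)\ge0$ for all $C\in\mC$.
\end{Lem}
\begin{proof}
We first find one admissible frame. If $S$ is minimal, it is a conic bundle \cite{Isk}, and we take the class of the fibre. If $S$ has a line over $F$, contract it and take the five conic classes of the quintic surface.

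Otherwise contract a Galois stable set of disjoint lines. The result is not of degree $7$, nor the plane, nor its blow-up in one point, since each of these would give a line of $S$ over $F$. So it is a quadric or a sextic surface, with two or three conic classes. If three classes do not form an orbit, they contain a stable pair.

Now replace $C$ by $\omega-C$ whenever $\lambda(\omega-2C)<0$. Since $\lambda$ is invariant, the new set is a frame, isomorphic to the old one as a Galois set.
\end{proof}

\subsection{Linear models}
Let $\mC$ be admissible with $m\ge2$, and let $K$ be the \'etale algebra of the Galois set $\mC$. Over $\bar F$ the group $W(D_5)$ has one orbit of frames for $m=2,3$ and two orbits for $m=5$. Checking one representative of each, we see that the lines orthogonal to $\mC$ are disjoint. Let $E$ be their sum. Contracting them presents $S$ as the blow-up of a surface $S'$ in a finite scheme $Z=\operatorname{Spec}L$.

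In each case there are a connected group $G$ with $K^\times\subset G\subset GL_2(K)$ and a $G$-torsor $M^\circ\to S'$. Here $M^\circ\subset M^*$ is open, and its complement in $M$ has codimension at least two. Let $H$ be the common kernel of the geometric characters of $G$.
$$\begin{array}{|l|c|c|c|c|c|}\hline
\text{model}&m&S'&[L:F]&G&H\\ \hline
\text{quadric}&2&\text{degree }8&4&K^\times&1\\ \hline
\text{sextic}&3&\text{degree }6&2&K^\times J^\times&1\\ \hline
\text{quintic}&5&\text{degree }5&1&K^\times GL_2&SL_2\\ \hline
\text{plane}&5&S&0&K^\times\diag(1,\mathbb G_m)u(V)&u(V)\\ \hline
\end{array}$$
We describe the torsors, writing $(x_i,y_i)$ for the geometric coordinates on $M$.

{\sl Quadric.} Since $S'$ has a point, it is the Weil restriction of $\PP^1_K$. We take $M^\circ=M^*$.

{\sl Sextic.} The surface $S'$ is toric, and $x_i,y_i$ are the coordinates attached to opposite sides of the hexagon of lines. The open orbit has a rational point, so $S'$ is a twist by a homomorphism to $S_3\times S_2$. Thus $M=K\otimes J$, with $K$ a cubic field and $J$ a quadratic algebra. If $J$ were split, $S$ would be a blow-up of the plane, and the conic through the five points would give a line over $F$. Hence $J$ and $K\otimes J$ are fields.

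{\sl Quintic.} The set $M^\circ$ consists of five non-zero vectors, no three of them proportional. Every quintic del Pezzo surface is such a quotient \cite[Section 3.1]{Sk}. The variety $M^\circ/SL_2$ is open in the cone over $Gr(2,5)$.

{\sl Plane.} This is Nagata's construction, see \cite{Mu}. The frame consists of the classes $\ell_0-\ell_i$, for a presentation of $S$ as the blow-up of $\PP^2$ in points $P_1,\dots,P_5$. The presentation is defined over $F$, because $\sum C=2\ell_0+\omega$. Lift $(P_i)$ to $K^3$ and put
$$V=\Big\{a\in K:\sum a_iP_i=0\Big\},\quad b=x_1\cdots x_5\sum\frac{y_i}{x_i}P_i,\quad b_i=\frac{b\wedge P_i}{x_i}.$$
Let $M^\circ$ be the set where the polynomial vectors $b,b_1,\dots,b_5$ are non-zero. The universal torsor of $S$ consists of the tuples $(b,x_i,b_i)$ with $b\ne0$, $0\ne b_i\in P_i\wedge\bar F^3$ and $b\wedge P_i=x_ib_i$. At most one $x_i$ vanishes there. Solving the linear equations for $y$ shows that $M^\circ$ is a $V$-torsor over it.

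\smallskip
In all four cases $M^\circ$ has only constant units and trivial Picard group. Hence $X=M^\circ/H$ is a universal torsor of $S'$ under $T'=G/H$. Let $d_i$ be the character of $T'$ given by the $i$-th determinant, and let $\partial$ be the determinant of the action on $\operatorname{Lie}H$. The anticanonical class of $S'$ is $\omega'=\sum d_i-\partial$.

The class $C_i\in\mC$ is given by the pencil that does not involve the $i$-th vector. In the four models this is $(x_j:y_j)$, $(x_jy_k:x_ky_j)$, the cross ratio, and $b_i$. Computing degrees gives $d_i+2C_i=\omega'$, that is,
\begin{equation}\label{di}
d_i-E=\omega-2C_i.
\end{equation}

The surface $S$ is $F$-rational, so $H^1(F,T)=0$ and the torsor $\mT$ is unique. One has $T=T'\times L^\times$. There are a projection $\mT\to X$ and a smooth morphism $e:\mT\to L$ given by the equations of the exceptional curves. Put $\Delta=\Nm_{L/F}e$, with $\Delta=1$ if $L=0$. The open set $\{\Delta\ne0\}$ is the product of $L^\times$ and the part of $X$ over $S'-Z$. The gauge form is $dx\,de/\Delta^2$.

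\subsection{The conic model}
Let $S$ be minimal and $\mC=\{C\}$. Now $K$ denotes the quartic algebra of singular fibres of $S\to\PP^1$, and $L/K$ the quadratic algebra of their components. By minimality every $L_j$ is a field.

Let $\mT$ be any universal torsor. The equations of the eight components give a morphism $z:\mT\to L$. Each product $z_iz_i'$ is the equation of a fibre. Hence $\Nm_{L/K}z$ takes values in a plane $W\subset K$, and
\begin{equation}\label{generic}
\text{any two of the four geometric coordinates are independent on }W.
\end{equation}
So $z$ maps $\mT$ to the smooth six-dimensional cone
$$\mV=\{z\in L:\ \Nm_{L/K}z\in W-\{0\}\}.$$
We give $\mV$ its Leray form, on which $T$ acts by $2C$. The two components of a fibre are conjugate. Therefore $t_\lambda$ acts on $\mV$ as a positive scalar $t$, with $|t|^4=\la2C\ra$. Put $\Delta=\Nm_{L/F}z$.

\begin{Lem}\label{bundle}
The torsor $\mT$ is open in a $T$-equivariant vector bundle $\mE\to\mV$ of rank two, with complement of codimension two. A geometric fibre of $\mT$ is the complement of the origin and of at most two lines. No lines are removed where $\Delta\ne0$.
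\end{Lem}
\begin{proof}
Over $\bar F$, cover $\PP^1$ by affine open sets containing one singular fibre each. Over such a set, $S$ is the blow-up of a trivial $\PP^1$-bundle in a point. Its universal torsor has toric coordinates $(z_1,z_1',x,y)$. The coordinate on the base is $z_1z_1'$, and the pairs $(x,y)$, $(z_1,y)$, $(z_1',x)$ are non-zero.

The corresponding part of $\mT$ is the product of this torsor with $\mathbb G_m^4$. The extra coordinates are $z_2,z_3,z_4$ and the equation of one further fibre outside the open set. The map to $\mV$ forgets $x$ and $y$, and the cocharacter $D\mapsto D\cdot C$ scales them. So the graded algebra $z_*\mO_\mT$ is locally a polynomial algebra in two variables of degree one. It is defined over $F$, and $\mE$ is its relative spectrum.
\end{proof}

\subsection{Reduction to one model}
Let $\theta^*(\phi)$ be the sum of $\phi$ over the points of $\mT(F)$ with $\Delta\ne0$. Clearly $\theta\le\theta^*$.

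\begin{Prop}\label{model}
Let $\mC$ be admissible and $\lambda(\omega-2C)\ge0$ for $C\in\mC$.
\begin{enumerate}
\item One has $\theta^*(t_\lambda\phi)\ll B$. The points $x$ with $|\Delta(t_\lambda^{-1}x)|_v\le\epsilon$ for some $v\in\Sigma$ contribute $O(\epsilon^cB)$.
\item If $\Delta$ is invertible on the support of $\phi_\Sigma$ and $\lambda$ is $\delta$-regular, then $\theta^*(t_\lambda\phi)=B(\int\phi+o(1))$.
\end{enumerate}
\end{Prop}

Let us deduce Theorem \ref{main}. Choose the frame by Lemma \ref{transition}. Part (1) is immediate. For the upper bound in part (2), cut off $\phi_\Sigma$ near $\Delta=0$ and use both parts of the proposition. For the lower bound, approximate $\phi_\Sigma$ from below by functions supported over $U(F_\Sigma)$, for which $\theta=\theta^*$.

Section \ref{final} shows that part (1) alone bounds the number of points of height at most $\sB$ in $U(F)$ by $O(\sB(\log\sB)^{\rho-1})$. If $S$ has no line over $F$, a rational point on a line also lies on a conjugate line, so $S(F)-U(F)$ is finite. In that case
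\begin{equation}\label{zeta}
\sum_{x\in S(F)}\sH(x)^{-\sigma}<\infty,\qquad\sigma>1.
\end{equation}
We use (\ref{zeta}) only in the proofs of part (2).

\section{The functional $\theta$ in a linear model}\label{lin}

\subsection{Unfolding}
Write $t_\lambda=(t',s)$ and $N=\la E\ra=|s|_L$. Lift $t'$ to $g_\lambda\in G(F_\infty)$. In the first three models we take $g_\lambda$ scalar; in the sextic model this is possible because $J$ is a field. In the plane model we take $g_\lambda=\diag(a,ab)$, where $a_j$ and $b$ are positive reals.

Let $e$ run over $s^{-1}L^\times$, and put $\phi_e(x)=\phi(x,e)$. Choose a test function $\Phi^0$ on $M^\circ(\A)$ whose integral along $H(\A)$ is $1$ over the projection of the support of $\phi$. Put $\Phi_e=\Phi^0\phi_e$. Since $H^1(F,H)$ is trivial,
\begin{equation}\label{unfold}
\theta^*(t_\lambda\phi)=\sum_e\theta_X(t'\phi_e)=\la\partial\ra^{-1}\sum_e\int_{[H]}\sum_{w\in M^\circ(F)}\Phi_e((hg_\lambda)^{-1}w)\,dh.
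\end{equation}
In the quintic model this writes $\theta_X$ as a theta lift of the constant function on $SL_2$, as Getz \cite{Ge} does for quadric cones. Note that $\vol[H]=1$ and
\begin{equation}\label{B}
B=\la\partial\ra^{-1}|\det g_\lambda|_KN^{-1}.
\end{equation}

Let $\fp\notin\Sigma$. For $x\in S'(\mO_\fp)$, let $\nu_\fp(x)$ be the largest $k$ such that $x\equiv z\bmod\fp^k$ for some $z\in Z(\mO_\fp)$, or $0$ if there is no such $z$. We use the same notation on $X(\mO_\fp)$. A pair $(x,e)$ lies in $\mT(\mO_\fp)$ exactly when $x\in X(\mO_\fp)$ and $e$ has valuation $\nu_\fp(x)$ at the prime of $L$ given by $z$, and $0$ at the other primes above $\fp$.

So an $e$ with $\phi_e\ne0$ determines an ideal $\fn=\prod\fp^{k_\fp}$ and points $z_\fp$ for $\fp\mid\fn$. Let $Y=M^*/K^\times$ and $Y^\circ=M^\circ/K^\times$. Let $\Xi(e)$ be the set of $\xi\in Y^\circ(\mO_\Sigma/\fn)$ lying over the points $z_\fp$. If $L\ne0$, then $Y^\circ\to S'$ is a torsor under the trivial group, a one-dimensional torus, or $PGL_2$. Hence
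$$|\Xi(e)|\le\kappa(e)\Nm\fn^{m-2},\qquad\kappa(e)=\prod_{\fp\mid\fn}(1+q^{-1}).$$

For $\fp^k\|\fn$, lift $\xi$ to $w_0\in M^\circ(\mO_\fp)$ over $z_\fp$, and complete it to a basis $w_0,w_1$. Let $g_\xi$ have columns $w_0,\varpi^kw_1$ at such $\fp$, where $\varpi$ is a uniformizer. At all other places let $g_\xi=1$.

\subsection{The upper bound}
Outside $\Sigma$, the support of $\Phi_e$ is covered by the sets $g_\xi\prod M^*(\mO_\fp)$.

There is a similar cover at $v\in\Sigma$. If $\Delta(e)$ is small at $v$, the support lies over points of $S'$ at distance $O(\Delta(e))$ from $Z(F_v)$. Since $Y^\circ\to S'$ is a submersion, the image of the support in $Y$ is covered by $O(|\Delta(e)|_v^{2-m})$ balls of that radius. The part over one ball lies in $k\diag(1,\Delta(e))\Omega_v$. Here $k$ is in a maximal compact subgroup, and $\Omega_v\subset M^*(F_v)$ is a fixed compact set. If $\Delta(e)$ is not small at $v$, one such set suffices.

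Altogether, the support of $\Phi_e$ is covered by $O(\kappa(e)N^{m-2})$ sets $g\Omega$, with $\Omega\subset M^*(\A)$ fixed and compact and $|\det g|_j\asymp N^{-m_j}$. By (\ref{di}),
$$|\det(hg_\lambda g)|_j\asymp\la\omega-2C\ra^{m_j}\ge1$$
for $C$ in the $j$-th orbit. By Lemma \ref{prim}, each set contributes $O(|\det g_\lambda|_KN^{-m})$ to the inner sum in (\ref{unfold}).

Now $\kappa(e)\le\sum_{\fd\mid e}\Nm\fd^{-1}$, where $\fd$ runs over ideals of $L$. So (\ref{box}) gives
$$\sum_e\kappa(e)\ll N\sum_\fd\Nm\fd^{-2}\ll N.$$
If $|\Delta(e)|_v\le\epsilon$, then $e$ has absolute value at most $\epsilon^{1/4}$ at some place above $v$, and (\ref{box}) gives $O(\epsilon^{1/4}N)$ instead. With (\ref{B}) this proves Proposition \ref{model}(1).

\subsection{The cusp}
Assume from now on the hypotheses of Proposition \ref{model}(2). Then $e_\Sigma$ lies in a compact subset of $L_\Sigma^\times$. So $\Nm\fn\asymp N$, and the data $(k_\fp,z_\fp)$ determine $e$ up to $O(1)$ choices. The set of triples $(e,\xi,h)$ has measure $O(N^{m-1})$.

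\begin{Lem}\label{dense}
The element $hg_\lambda g_\xi$ is $B^{\delta/3}$-dense outside a set of triples of measure $o(N^{m-1})$.
\end{Lem}
\begin{proof}
By regularity $|\det(hg_\lambda g_\xi)|_j\gg B^\delta$. So density holds if all $\mu_j\gg B^{-\delta/2}$.

{\sl Quintic model.} Fix $e$ and $\xi$. Apply Lemma \ref{nondiv}, with $\alpha=1$, to the image of the measure on $[SL_2]$. The polynomial $P_w$ is constant only if the first coordinate of $h_\infty^{-1}w$ vanishes in the $j$-th factor. This happens for a null set of $h$.

{\sl Plane model.} If $b\ge1$, then $\mu_j(hg_\lambda)=|b|_j^{-1}$. Hence $|\det|_j\mu_j=|a|_j^2\ge B^{2\delta}$, because $x_i$ has degree $\ell_i$. If $b\le1$, apply Lemma \ref{nondiv} with $\alpha\in V(F)\cap K^\times$. Such an $\alpha$ exists because any four of the $P_i$ span. Only $w=(0,1)$ gives a constant polynomial, and its value is $|b|_j^{-1}\ge1$.

{\sl Quadric and sextic models.} We claim that for $\sigma>1$
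\begin{equation}\label{rankin}
\sum_{e,\xi}\sum_{w\in Y(F)}\big(N^{m-1}\mu(g_\xi,w)\big)^{-\sigma}\ll_\sigma1.
\end{equation}
It follows that $O(N^{(m-1)\sigma}B^{-\delta/2})$ pairs have $\mu(g_\xi)\le B^{-\delta/2}$. Since $N\le B^{O(1)}$, this is $o(N^{m-1})$ for $\sigma$ close to $1$. For the remaining pairs all $\mu_j\gg B^{-\delta/2}$, by (\ref{siegel}).

To prove the claim, note that every $w\in Y(F)$ has an image $x\in S'(F)$. In the sextic model $x$ lies in the open orbit, because $K\otimes J$ is a field. Since $Z(F)$ is empty, $x$ is also a point of $S$.

Put $\sH_Y(w)=\mu(1,w)$. The left side of (\ref{rankin}) is $\ll\sum_w\sH_Y(w)^{-\sigma}\prod_{\fp\notin\Sigma}\Pi_\fp(w)$, where
$$\Pi_\fp(w)=1+\sum_{z\in Z(\mO_\fp)}\sum_{k\ge1}\sum_\xi q^{-\sigma((2m-1)k-2\sum c_i)}.$$
Here $\xi\in Y^\circ(\mO_\fp/\fp^k)$ lies over $z$, and $c_i\le k$ is the order of contact between the $i$-th geometric coordinates of $w$ and $\xi$. Indeed, the $i$-th coordinate multiplies $\mu$ by $q^{k-2c_i}$.

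Let $c_-$ and $c_+$ be the least and the greatest $c_i$, and put $\nu=\nu_\fp(x)$. Then $c_-\le\nu$ and
$$(2m-1)k-2\sum c_i\ge(k-2c_-)+2(k-c_+).$$
The number of $\xi$ with given $c_+$ is $O(q^{k-c_+})$. For $m=2$ there is only one $\xi$. For $m=3$ the point $z$ lies in the open orbit, so the torus $G/K^\times$ acts freely on each coordinate of $\xi$.

For each $k\le\nu$ there is at most one term with $c_-=k$, and it equals $q^{\sigma k}$. The other terms with a given $k$ contribute $O(q^{\sigma(2\min(k-1,\nu)-k)})$. Therefore
$$\Pi_\fp(w)\le q^{\sigma\nu}(1+O(q^{-\sigma})).$$

Let $\sH'$ be an anticanonical height on $S'$. Since $\omega=\omega'-E$, one has $\sH(x)\ll\sH'(x)\prod q^{-\nu_\fp(x)}$. By (\ref{zeta}), it remains to show that
$$\sum_{w\mapsto x}\sH_Y(w)^{-\sigma}\ll\sH'(x)^{-\sigma}.$$
For $m=2$ this is trivial. For $m=3$ put $r_i=y_i/x_i$. Up to bounded factors at $\Sigma$, the local factors of $\sH_Y$ and $\sH'$ can be taken to be $\prod_i\max|r_i|^{\pm1}$ and $\max|r_i/r_j|$. The sum runs over an orbit of $R(F)$, where $R=G/K^\times$ multiplies all $r_i$ by a common factor $\gamma$. It is bounded by a constant times the integral over $R(\A)$, with $\vol R(\mO_\fp)=1$. If $r_*$ has the median absolute value, then
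$$\prod_i\max|\gamma r_i|^{\pm1}\ge\max|r_i/r_j|\cdot\max|\gamma r_*|^{\pm1}.$$
The integral of $(\max|\gamma r_*|^{\pm1})^{-\sigma}$ is $O(1)$ at $v\in\Sigma$, and at most $1+O(q^{-\sigma})$ elsewhere. This proves (\ref{rankin}).
\end{proof}

\subsection{The main term}
Decompose $\Phi_e=\sum_\xi\Phi_{e,\xi}$ according to the class in $Y^\circ$ modulo $\fn$. Outside a set of arbitrarily small measure, $h$ has a representative in a fixed compact subset of $H(F_\Sigma)\prod H(\mO_\fp)$.

For a dense triple we apply Lemma \ref{sieve} to $g=hg_\lambda g_\xi$, $\Phi=\Phi_{e,\xi}\circ g_\xi$ and $N_0=\Nm\fn$. For $M_0$ we take the complement of the preimage of $S'-Z$, which is $G$-stable. Conditions (1) and (2) are clear.

To check (3), let $\fp^k\|\fn$. The vector $\alpha w_0+\varpi^k\beta w_1$ is in the support exactly when $\alpha$ is a unit and the differential of $Y^\circ\to S'$ does not kill $\beta/\alpha$ modulo $\fp$. The failure of these conditions lies in a hypersurface of bounded degree.

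For the excluded triples, both the sum and its expected value are $O(|\det g_\lambda|_KN^{-m})$, by Lemma \ref{prim}. So (\ref{unfold}), (\ref{B}) and Lemma \ref{dense} give
$$\theta^*(t_\lambda\phi)=B\Big(N^{-1}\sum_e\psi(e)+o(1)\Big),\qquad\psi(e)=|e|_L^{-2}\int_{X(\A)}\phi_e.$$
If $L=0$ we are done.

Otherwise $\psi=\psi_\Sigma\prod\psi_\fp$ is the density of the direct image of $\phi$ under $e$, so $\int\psi=\int\phi$. Since $e$ is smooth, $\psi_\fp$ is the normalized number of points in the fibre modulo $\fp$. It equals $1+O(q^{-2})$ on units. It equals $1+O(q^{-1})$ if exactly one prime above $\fp$ divides $e$ and that prime has degree one. In the remaining cases it is zero, and $e$ is divisible by a squarefree ideal above $\fp$ of norm at least $q^2$.

If we keep only the factors with $q\le P$, the average over $e$ is a Riemann sum. It tends to the integral, since all $s_j\to\infty$. By (\ref{box}), the omitted factors change the average by
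$$\ll\sum_{q>P}q^{-2}+\sum_{\Nm\fd>P}\Nm\fd^{-2+\epsilon}\ll P^{-1/2}.$$
Letting $P\to\infty$ proves Proposition \ref{model}(2) for linear models.

\section{The cone $\mV$}\label{cone}

We keep the notation of the conic model and put $Q=|t|^4$. Let $l$ be the number of factors of $K$, and let $\chi=\prod\chi_j$ be the quadratic character of $L/K$. Every $\chi_j$ is non-trivial. We write $\fP$ for primes of $K$ and $n=\Nm_{L/K}z$. The number of ideals of $L$ with norm $(n)$ is $r_0(n)=\sum_{\fd\mid n}\chi(\fd)$.

\begin{Prop}\label{base}
\begin{enumerate}
\item For compact $\Omega\subset\mV(F_\Sigma)\prod\mV(\mO_\fp)$, there are $O(Q)$ points $z\in\mV(F)\cap L^\times$ with $z/t\in\Omega$. Among them, $O(\epsilon^cQ)$ have $|\Delta(z/t)|_v\le\epsilon$ for some $v\in\Sigma$.
\item Let $\psi=\psi_\Sigma\prod\psi_\fp$, with $\psi_\Sigma\in C_c(\mV(F_\Sigma)\cap L_\Sigma^\times)$. Suppose that $\psi_\fp:\mV(\mO_\fp)\to[0,1]$ is defined modulo $\fp$, equals $1+O(q^{-2})$ on units and $1+O(q^{-1})$ elsewhere, and has integral $1+O(q^{-2})$. Then
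$$\sum_{z\in\mV(F)}\psi(z/t)=Q\Big(\int\psi+o(1)\Big),\qquad t\to\infty.$$
\end{enumerate}
\end{Prop}

This is a divisor problem for a binary quartic form. We treat the small divisors by lattice counting, as Daniel \cite{Da} does. The non-trivial class characters are handled by an upper bound sieve, as in Woo's work on Ch\^atelet surfaces \cite{Woo}. For the middle divisors we use unipotent flows; compare Marklof's treatment of theta sums \cite{Ma}.

\subsection{Two upper bounds}
Let $\iota(\fd)$ be the index of $\Lambda_\fd=\{n\in W(\mO_\Sigma):\fd\mid n\}$ in $W(\mO_\Sigma)$. Fix a compact set $\Omega\subset(W-\{0\})(F_\Sigma)$. Let $\mN$ be the set of $n\in W(\mO_\Sigma)\cap K^\times$ with $n/t^2\in\Omega$. Let $\mN(\fm,k)$ consist of those $n$ that have content $\fm\subset\mO_\Sigma$ and, if $k>0$, satisfy $|n/t^2|_{v'}\le2^{-k}$ at some place $v'$ of $K$ above $\Sigma$. A {\sl window} is a set of ideals defined by $D_j\le\Nm\fd_j<2D_j$ for all $j$.

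\begin{Lem}\label{shiu}
\begin{enumerate}
\item For any window, there are $O(Q)$ pairs $(n,\fd)$ with $n\in\mN$, $\fd\mid n$ and $\fd$ in the window.
\item Let $f$ be multiplicative, with $0\le f(\fP)\le4$ and $f(\fP^i)=(i+1)^2$ for $i\ge2$. Uniformly in $f$,
$$\sum_{n\in\mN(\fm,k)}f(n)\ll\frac{2^{-ck}Q}{\Nm\fm^{3/2}}\,\mathcal M_f,\qquad\mathcal M_f=\exp\sum_{\Nm\fP\le Q}\frac{f(\fP)-1}{\Nm\fP}.$$
\end{enumerate}
\end{Lem}
\begin{proof}
We first reduce to $\fm=1$. Divide $n$ by a generator of $\fm$ that equals a positive real up to a compact subset of $F_\Sigma^\times$. This replaces $Q$ by $Q/\Nm\fm^2$. In (1), factor $\fd$ into a divisor of $\fm$ and a divisor of the new vector. In (2), raise $f(\fP)$ to $4$ for $\fP\mid\fm$. These steps, and the change of range in $\mathcal M_f$, cost $O(\Nm\fm^\epsilon)$.

Let $n$ be primitive. By (\ref{generic}), at most one prime above each $\fp$ divides $n$, and it has degree one. So $\iota(\fd)=\Nm\fd$ for $\fd\mid n$. Also by (\ref{generic}), for large $k$ the condition at $v'$ forces $K_{v'}=F_v$, and it confines $n/t^2$ to a strip of volume $O(2^{-k})$. Lemma \ref{prim} over $F$ gives
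\begin{equation}\label{strip}
\#\{n\in\mN(1,k):\fd\mid n\}\ll1+2^{-k}Q/\Nm\fd.
\end{equation}

(1) Fix the dyadic sizes $2^{-k_{v'}}$ of all $|n/t^2|_{v'}$, and let $k=\max k_{v'}$. Then the complementary divisor $(n)/\fd$ lies in $O(1)$ windows. One of the two divisors has norm $O(2^{-k/2}Q)$. Summing (\ref{strip}) over that divisor gives $O(2^{-k/2}Q)$. This is summable over the $k_{v'}$.

(2) We follow Erd\H os and Shiu \cite{Sh}. Let $Z$ be a small fixed power of $Q$. The set is empty unless $2^k\ll Q^2$. If $2^k>Z$, the claim follows from (\ref{strip}), since $f(n)\ll Q^\epsilon$ and $\mathcal M_f\gg Q^{-\epsilon}$. So let $2^k\le Z$.

List the prime factors of $n$ with multiplicity, by increasing norm, keeping equal primes together. Let $\fb$ be the longest initial product of norm at most $Z$. Let $y$ be the norm of the next prime, or $y=\infty$ if there is none. If that prime divides $\fb$, include one more copy of it in $\fb$.

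Define $i\ge1$ by $Z^{1/(i+1)}<\min(y,Z)\le Z^{1/i}$. Then $Z^{1-1/i}\le\Nm\fb\le Z^2$. The primes of $\fb$ have norm at most $Z^{1/i}$, and those of $(n)/\fb$ have norm greater than $Z^{1/(i+1)}$. Hence $f(n)\le A_0^if(\fb)$ for a constant $A_0$.

For given $i$ and $\fb$, apply Selberg's sieve in the strip, with the primes $\fp$ that do not lie below $\fb$. The remainders are negligible because $Z$ is a small power of $Q$. The number of $n$ is
$$\ll\frac{2^{-k}Q}{\Nm\fb}\Big(\frac i{\log Z}\Big)^l\prod_{\fP\mid\fb}(1+\Nm\fP^{-1})^4.$$
Let $A$ be a large constant and $\sigma=Ai/\log Z$. If $\sigma\le1/3$, insert the factor $(\Nm\fb/Z^{1-1/i})^\sigma\ge1$ and extend the sum over $\fb$ to an Euler product. Since
$$\sum_{\Nm\fP\le Z^{1/i}}(\Nm\fP^\sigma-1)/\Nm\fP\ll_A1,$$
the contribution is $\ll i^lA_0^i\exp(-Ai)\,2^{-k}Q\mathcal M_f$. This is summable in $i$.

If $\sigma>1/3$, then $\fb$ has norm at least $Z^{1/2}$ and is composed of boundedly many distinct primes, all of bounded norm. By (\ref{strip}), such $n$ contribute $O(2^{-k}Q^{1+\epsilon}Z^{-1/2})$.
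\end{proof}

\subsection{A unipotent period}
Let $W^\perp\subset K$ be the annihilator of $W$ under the trace form. It also satisfies (\ref{generic}). Put $a_t=\diag(t,t^{-1})$.

\begin{Lem}\label{equi}
Let $\mF$ be a bounded continuous function on $SL_2(K)\backslash SL_2(\A_K)$, invariant under a compact open subgroup of the finite adelic group. Then
$$\int_{[W^\perp]}\mF(u(\alpha)a_t)\,d\alpha\to\int\mF,\qquad t\to\infty.$$
\end{Lem}
\begin{proof}
By strong approximation we work on $\Gamma\backslash SL_2(K_\infty)$, where $\Gamma\subset SL_2(\mO_K)$ is a congruence subgroup. Put $U_0=u(W^\perp(F_\infty))$. Let $\nu_t$ be the invariant probability measure on the torus $\Gamma\backslash\Gamma U_0a_t$. It is ergodic for a generic one-parameter subgroup of $U_0$.

Lemma \ref{nondiv} applies with an invertible $\alpha\in W^\perp(F)$, since the only constant polynomial has the value $|t|_j^2\ge1$. So every limit $\nu$ of a sequence of the $\nu_t$ is a probability measure.

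We use the theorem of Mozes and Shah \cite[Theorem 1.1]{MS} on limits of ergodic measures for unipotent flows. It says that $\nu$ is the invariant measure on a closed set $\Gamma\backslash\Gamma H_1g$, for a connected group $H_1$. The subgroup $H_1'$ generated by the unipotent one-parameter subgroups of $H_1$ acts ergodically on $(\Gamma\cap H_1)\backslash H_1$. Moreover $\operatorname{supp}\nu_t\subset(\operatorname{supp}\nu)g_t$ far along the sequence, with $g_t\to1$. Thus there are $\gamma_t\in\Gamma$ with
$$\gamma_tU_0\gamma_t^{-1}\subset H_1',\qquad\gamma_ta_t\in H_1gg_t.$$

The complexified Lie algebra of $H_1'$ lies in a product of copies of $\mathfrak{sl}_2$. Suppose that one projection, belonging to $K_j$, is not onto. Its image is generated by nilpotent elements, so it fixes a unique line. This line is spanned by $\gamma_tw_0$, where $w_0=(0,1)$. It is therefore $K_j$-rational, and the $j$-th component of $\gamma_tw_0$ is independent of $t$ up to a unit.

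The group $\Gamma\cap H_1$ normalizes $H_1'$, so it acts on this line by units. By Borel density $H_1'$ preserves the line at every archimedean place of $K_j$, and hence fixes it pointwise. By ergodicity $(\Gamma\cap H_1)H_1'$ is dense in $H_1$. So $H_1$ acts on the line by scalars of norm one. It follows that $\|a_t^{-1}w_0\|_j=\|(\gamma_ta_t)^{-1}\gamma_tw_0\|_j$ is bounded. But it equals $|t|_j$, a contradiction.

So all projections are onto. By (\ref{generic}), the projection to any two factors contains a two-dimensional abelian subalgebra. It is therefore not the graph of an isomorphism. By Goursat's lemma $H_1=SL_2(K_\infty)$.
\end{proof}

For an ideal $\fd$ put $x(\fd)=(\Nm\fd_j/|t|_j)_j\in\R_{>0}^l$.

\begin{Lem}\label{middle}
For $\Psi\in C_c^\infty(K_\Sigma^\times\times\R_{>0}^l)$ one has
$$\sum_\fd\chi(\fd)\sum_{n\in\Lambda_\fd}\Psi(n/t^2,x(\fd))=o(Q).$$
\end{Lem}
\begin{proof}
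Let $I$ be the compact group of idele classes of $K$ with all $|\cdot|_j=1$. Let $\Phi$ be the function on $\A_K^2$ that is the characteristic function of the integral points outside $\Sigma$, and
$$\Phi_\Sigma(x,y)=\Psi\big(xy,(|x|_j)_j\big)\chi_\Sigma(x)\varsigma(x).$$
Here $\varsigma\in C_c^\infty(K_\Sigma^\times)$ has integral one on the relevant fibres of $x\mapsto(|x|_j)_j$. Unfolding the sum over $x$ shows that our expression equals
$$\int_I\chi(a)\sum_{x,y\in K,\ xy\in W}\Phi\big(ax/t,\ y/(at)\big)\,da.$$

Detect the condition $xy\in W$ by an integral over $[W^\perp]$, and apply Poisson summation in $y$. With $\hat\Phi$ the partial Fourier transform, we obtain
$$Q\int_{[W^\perp]}\mF(u(\alpha)a_t)\,d\alpha,\qquad\mF(g)=\int_I\chi(a)\sum_{w\in K^2}\hat\Phi(ag^{-1}w)\,da.$$

The function $\mF$ is bounded. To see this, take $g=\diag(b,b^{-1})k$ in a Siegel set and apply Poisson summation in the first coordinate. The inner sum becomes $|b|_K\sum\Phi_k(bx/a,aby)$, with $\Phi_k$ in a compact family of Schwartz functions. The terms with $(x_j,y_j)=0$ do not depend on $a_j$, so they are killed by $\chi_j$. The sum of the other terms decreases rapidly in $b$.

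By Siegel's mean value formula, the mean over $g$ of the inner sum does not depend on $a\in I$. Hence $\int\mF=0$, and Lemma \ref{equi} finishes the proof.
\end{proof}

\subsection{Integral points}
Let $\bar\mV=\{z:\Nm_{L/K}z\in W\}$.

\begin{Lem}\label{integral}
Let $\psi$ be the product of $\psi_\Sigma\in C_c^\infty(L_\Sigma^\times)$ and the characteristic function of the integral elements outside $\Sigma$. Then
$$\sum_{z\in\mV(F)}\psi(z/t)=Q\Big(\int_{\mV(F_\Sigma)}\psi_\Sigma\cdot\prod_{\fp\notin\Sigma}\vol\bar\mV(\mO_\fp)+o(1)\Big),$$
and $\vol\bar\mV(\mO_\fp)=1+O(q^{-2})$.
\end{Lem}
\begin{proof}
{\sl Step 1: class characters.} Let $L^1$ be the kernel of $\Nm_{L/K}$. The group $[L^1]$ is compact, of volume $2^l$. Apply Poisson summation on $L^1$ to the sum over the $z$ of a given norm $n$. We get a sum over the characters $\vartheta$ of $[L^1]$ that are unramified outside $\Sigma$.

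The term of $\vartheta$ is at most $A_\vartheta f_\vartheta(n)$ in absolute value, where $\sum A_\vartheta<\infty$ because $\psi_\Sigma$ is smooth. Here $f_\vartheta$ is as in Lemma \ref{shiu}. It vanishes at inert primes. At a split prime it equals $|1+\vartheta_\fP|$, where $\vartheta_\fP$ is the value of the Hecke character $z\mapsto\vartheta(z/\bar z)$ at a prime above $\fP$.

One has $\mathcal M_{f_\vartheta}\le\mathcal M_{f_1}\ll1$. If $\vartheta\ne1$, the Hecke character is non-trivial on some $L_j$. It is trivial on the ideles of $K_j$, so it is not a power of the norm. The inequality $|1+\vartheta_\fP|\le(3+\operatorname{Re}\vartheta_\fP)/2$ then gives $\mathcal M_{f_\vartheta}\ll_\vartheta(\log Q)^{-1/4}$. By Lemma \ref{shiu}(2) and dominated convergence, the non-trivial characters contribute $o(Q)$.

Let $\varrho_v$ be the density of the direct image of $\psi_v\,dz$ under the norm, and put $\mathcal L=\prod_jL^\Sigma(1,\chi_j)$. The trivial character gives
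$$2^{-l}\mathcal L^{-1}\varrho_\Sigma(n/t^2)\,r_0(n).$$
By the Hasse norm theorem this expression vanishes when $n$ is not a norm. So we may sum it over all $n\in W(\mO_\Sigma)$.

\smallskip
{\sl Step 2: the hyperbola method.} Let $\eta$ be a smooth function with $\eta(x)+\eta(1/x)=1$ that vanishes for $x\ge2$. On the support of $\varrho_\Sigma(n/t^2)$, reciprocity gives $\chi_j((n_j))=1$. So complementary divisors of $n_j$ have the same character, and our sum is
$$\mathcal L^{-1}\sum_\fd\chi(\fd)\sum_{n\in\Lambda_\fd}\Psi(n/t^2,x(\fd)),\qquad\Psi(n,x)=\varrho_\Sigma(n)\prod_j\eta\big(x_j|n|_j^{-1/2}\big).$$
All $x_j$ are bounded on the support of $\Psi$. Fix a large $R$, and put $\Psi_R=\Psi\cdot\eta(Rx_1\cdots x_l)$. Then $\Psi-\Psi_R$ has compact support, and it contributes $o(Q)$ by Lemma \ref{middle}.

\smallskip
{\sl Step 3: small divisors.} Let $\nu(\fd)$ be the minimum of $\prod_{v\in\Sigma}\|n\|_v$ over the non-zero $n\in\Lambda_\fd$. Apply (\ref{siegel}) over $F$ to the lattice $t^{-2}\Lambda_\fd$. It gives $|ab|\asymp Q/\iota(\fd)$ and $|a|\asymp Q^{1/2}/\nu(\fd)$. In particular $\nu(\fd)\ll\Nm\fd^{1/2}$. Moreover
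$$\sum_{n\in\Lambda_\fd}\Psi_R(n/t^2,x)=\frac Q{\iota(\fd)}\int_{W(F_\Sigma)}\Psi_R(n,x)\,dn+O\Big(\frac{Q^{1/2}}{\nu(\fd)}\Big).$$
For $|b|\ge1$ this is Poisson summation. For $|b|\le1$, both the sum and the main term are $O(|a|)$.

Consider a window, and put $D=\prod D_j$. Let $V\ll D^{1/2}$ be dyadic, and count the $\fd$ with $\nu(\fd)\asymp V$. Multiplying by a unit, we may put a minimal vector $n$ in a set $\mN$ with $V^2$ in place of $Q$. By Lemma \ref{shiu}(1), there are $O(V^2)$ ideals for which $n\in K^\times$.

If instead $n_j=0$, then $K_j=F$ and $n$ lies on a fixed line. There are $O(V)$ choices for $n$, $O(Q^{1/4})$ for $\fd_j$, and $O(Q^\epsilon)$ for the other components of $\fd$.

So the window has $\sum\nu(\fd)^{-1}\ll D^{1/2}+Q^{1/4+\epsilon}$. We have $D\asymp Qx_1\cdots x_l$, with $x_j\ll1$ and $x_1\cdots x_l\ll1/R$. Summing over the windows gives the total error $O(QR^{-1/3}+Q^{3/4+\epsilon})$.

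\smallskip
{\sl Step 4: the constant.} One has $\iota(\fP)=q$ for a prime of degree one. By (\ref{generic}), any other ideal $\fd\ne1$ above $\fp$ has $\iota(\fd)\ge q^{\max(2,i)}$, where $i$ is its largest exponent. Hence $\chi/\iota$ is the convolution of $\chi/\Nm$ with an absolutely summable function.

Consequently the sums of $\chi(\fd)/\iota(\fd)$ over $\Nm\fd_j\le D_j$ are bounded. As all $D_j\to\infty$, they tend to $\mathcal L\prod_\fp\sigma_\fp$, where
$$\sigma_\fp=L_\fp(1,\chi)^{-1}\sum_{\fd\mid\fp^\infty}\frac{\chi(\fd)}{\iota(\fd)}=1+O(q^{-2}).$$
The density $\varrho_\fp$ is $L_\fp(1,\chi)^{-1}$ times the local factor of $r_0$. Therefore $\sigma_\fp=\int_{W(\mO_\fp)}\varrho_\fp=\vol\bar\mV(\mO_\fp)$.

Finally, $\Psi_R(n,\cdot)$ is smooth with compact support on $\R_{\ge0}^l$, and its value at $0$ is $\varrho_\Sigma(n)$. By partial summation, the main terms add up to $Q(\int_{W(F_\Sigma)}\varrho_\Sigma\cdot\prod\sigma_\fp+o(1))$. Let $R\to\infty$.
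\end{proof}

\begin{proof}[Proof of Proposition \ref{base}]
(1) The norm $n$ is primitive. Let $2^{-k}$ be the size of the smallest $|n/t^2|_{v'}$. There are $r_0(n)\le f_1(n)$ choices for the ideal of $z$. By the unit theorem, each gives $O((1+k)^{O(1)})$ elements with $z/t\in\Omega$. Both claims now follow from Lemma \ref{shiu}(2).

(2) Add to $\Sigma$ the places above the primes $p\le P$, obtaining $\Sigma_P$. Define $\psi'$ as follows. At $\Sigma_P$, multiply $\psi$ by a cutoff that vanishes near $\Delta=0$. Outside $\Sigma_P$, take the characteristic function of the integral elements. Lemma \ref{integral} holds for $\psi'$, by approximation with smooth functions. Its constant tends to $\int\psi$ when the cutoff is removed and then $P\to\infty$.

We compare the sums of $\psi$ and $\psi'$. For fixed $P$, the effect of the cutoff on primitive $n$ is arbitrarily small, by (1). An imprimitive $n$ matters only if its content has norm greater than $P$. By Lemma \ref{shiu}(2), such $n$ contribute $O(QP^{-1/2})$.

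For primitive $n$, the omitted factors differ from $1$ by $O(P^{-1/2}\prod_{\fP\mid n}(1+\Nm\fP^{-1/2}))$. Lemma \ref{shiu}(2), with $f(\fP)=f_1(\fP)(1+\Nm\fP^{-1/2})$, bounds their effect by $O(QP^{-1/2})$.
\end{proof}

\section{The functional $\theta$ in the conic model}\label{conic}

The gauge forms of $\mT$ and $\mV$ give a volume form on the fibres of $\mE$. Over the image of the support of $\phi$, choose local trivializations of $\mE$ that preserve this form. We take finitely many at $\Sigma$, and integral ones outside $\Sigma$. For $z\in\mV(F)\cap L^\times$, the action of $t_\lambda$ then defines $g_z\in GL_2(F)\backslash GL_2(\A)$, and
$$\theta^*(t_\lambda\phi)=\sum_z\sum_{w\in F^2}\Phi_z(g_z^{-1}w),\qquad|\det g_z|=\la\omega-2C\ra=B/Q\ge1.$$
Here $\Phi_z$ is the restriction of $\phi$ to the fibre over $z/t$.

We use Section \ref{prel} with $F$ in place of $K$. The functions $\Phi_z$ are supported in one compact subset of $M^*(\A)$. So each inner sum is $O(B/Q)$, by Lemma \ref{prim}. Proposition \ref{base}(1) now gives Proposition \ref{model}(1).

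Assume the hypotheses of Proposition \ref{model}(2). Then $B^{4\delta}\le Q\le B^{1-\delta}$. We claim that only $o(Q)$ points $z$ have $\mu(g_z)\le B^{-\delta/2}$.

For such a $z$ take a minimal vector $w$. Since $\Delta(z)\ne0$, the pair $(z,w)$ lies in $\mT(F)$. Let $x\in S(F)$ be its image. Sections of $\omega$ are regular functions on $\mT$. By Lemma \ref{bundle} they extend to $\mE$, and they are quadratic on the fibres because $\omega\cdot C=2$. Evaluating a basis of sections at $t_\lambda^{-1}(z,w)$ gives
$$\sH(x)\ll B\|g_z^{-1}w\|^2=Q\mu(g_z)\le QB^{-\delta/2}.$$
The point $x$ determines the line through $n$. So it determines $n$ up to $O(1)$ choices, and $z$ up to $O(Q^\epsilon)$ choices. A minimal surface has no line over $F$, so the claim follows from (\ref{zeta}).

The other $g_z$ are $B^{\delta/2}$-dense. Put them in the form (\ref{siegel}) with $\gamma=1$. By Lemma \ref{bundle}, Lemma \ref{sieve} applies with $M_0=\{0\}$ and $N_0=\Nm((n))$. Hence
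$$\theta^*(t_\lambda\phi)=\frac BQ\sum_z\psi(z/t)+o(B),$$
where $\psi$ is the integral of $\phi$ along the fibres. The description of the fibres in Lemma \ref{bundle} and the equality $\int\psi_\fp=\vol\mT(\mO_\fp)$ show that $\psi$ satisfies the hypotheses of Proposition \ref{base}(2). Since $\int\psi=\int\phi$, this completes the proof of Proposition \ref{model} and of Theorem \ref{main}.

\section{Rational points of bounded height}\label{final}

We now prove Theorem \ref{manin}. It suffices to treat functions $f\ge0$ that depend on finitely many places.

Fix a universal torsor $\mT$ with adelic points. The metric on $\omega$ defines a function $\|x\|$ on $\mT(\A)$. It satisfies $\|tx\|=|\omega(t)|\,\|x\|$, and $\|x\|=\sH(\pi x)$ on $\mT(F)$. The quotient of the measure $\|x\|^{-1}dx$ by the Tamagawa measure of $T$ is the restriction of $\tau$ to $\pi(\mT(\A))$, see \cite{Sal,P98}.

The set $\pi(\mT(\A))$ is compact. So for $\epsilon>0$ there is a test function $\phi$, supported where $|\log\|x\||\le\epsilon$, with
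$$\int_{T(\A)}\phi(t^{-1}x)\,dt=f(\pi x).$$
Then $\int\phi=(1+O(\epsilon))\int_{\pi(\mT(\A))}f\,d\tau$.

Write $[T]=[T]^1\times\{t_\lambda\}$, with $[T]^1$ compact, and put
$$I(\sB)=\int_{[T]^1}\int_{\lambda(\omega)\le\log\sB}\theta(t_\lambda k\phi)\,d\lambda\,dk.$$
By unfolding, the sum of $f$ over the points of $U\cap\pi(\mT(F))$ of height at most $\sB$ lies between $I(\sB\exp(-\epsilon))$ and $I(\sB\exp\epsilon)$.

Apply the product formula to the equation of a Galois orbit of lines. It shows that the integrand vanishes unless $\lambda(\ell)\ge-O(1)$ for all lines. So $\lambda$ stays within bounded distance of $\fa^+$. The functions $k\phi$ are bounded by a single test function. Hence Theorem \ref{main}(1) gives $I(\sB)\ll\sB(\log\sB)^{\rho-1}$. This is the bound used for (\ref{zeta}).

The same estimate shows that the $\lambda$ that are not $\delta$-regular contribute at most $(O(\delta)+o(1))\sB(\log\sB)^{\rho-1}$. On the regular $\lambda$ we use Theorem \ref{main}(2) and dominated convergence in $k$. Since
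$$\int_{\lambda\in\fa^+,\ \lambda(\omega)\le\log\sB}\exp\lambda(\omega)\,d\lambda\sim\alpha\sB(\log\sB)^{\rho-1},$$
letting $\delta\to0$ and then $\epsilon\to0$ shows that $\mT$ contributes
$$\Big(\alpha\vol([T]^1)\int_{\pi(\mT(\A))}f\,d\tau+o(1)\Big)\sB(\log\sB)^{\rho-1}.$$

It remains to sum over the torsors. Let $h$ be the order of the kernel of $H^1(F,T)\to\prod_vH^1(F_v,T)$. We use three facts from the descent theory of Colliot-Th\'el\`ene and Sansuc \cite{CTS}.
\begin{itemize}
\item Only finitely many universal torsors have adelic points.
\item Every point of $S(F)$ lifts to a rational point of exactly one of them.
\item An adelic point lifts to exactly $h$ of them if it lies in $S(\A)^{\rm Br}$, and to none otherwise.
\end{itemize}
By Ono's theorem \cite{Ono}, $\vol([T]^1)=\beta/h$. The sum of the contributions is therefore the expression in Theorem \ref{manin}.\qed

\end{document}
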